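\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\wt}{\widetilde}
\newcommand{\Gam}{\operatorname{Gam}}
\newcommand{\Beta}{\operatorname{Beta}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Fluctuations of the arctic curve in the Aztec diamond\\ with random weights: the exponent $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

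\begin{abstract}
We study domino tilings of the Aztec diamond of order $n$ with independent Gamma weights.
We prove that, however weak the disorder, the boundary of the north polar region fluctuates on the scale $n^{1/2}$, and not on the Airy scale $n^{1/3}$.
The rescaled position has Gaussian tail bounds and its limit laws have no atoms.
The boundary is tight as a process on the time scale $n^{3/4}$, and a straight cut of the domain goes from negligible to strongly constraining within a window of order at most $n^{1/2}$.
The proof rests on an exact identity for a line ensemble with a defect column.
It shows that the free energy of one additional line, measured against a free polymer, is concentrated on the scale $n^{1/4}$.
\end{abstract}

\section{Introduction and main results}

A uniform domino tiling of the Aztec diamond of order $n$~\cite{EKLP92} is frozen outside the inscribed circle~\cite{JPS98}.
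Johansson~\cite{Jo05} showed that the boundary of a frozen region deviates from the circle by $n^{1/3}$ over distances $n^{2/3}$, with the Airy$_2$ process as scaling limit.
Ferrari and Vet\H o~\cite{FV19} cut the diamond along a line at distance $Rn^{1/3}$ from a tangent of the circle and obtained the hard-edge tacnode process.
The exponent $1/3$ has turned out to be very robust.
It holds for lozenge tilings of polygons~\cite{AH21}, and it survives interactions: Airy limits are now known for alternating sign matrices~\cite{Liao26} and for the domain-wall six-vertex model in a large range of weights~\cite{SixV26}.

Much less is known when the weights are random.
Disorder that is constant along rows or columns is treated in~\cite{BPZ25,MT25,Zog25}.
Independent weights have long been studied in physics as a model of a glassy surface~\cite{ZLH99}, but the first rigorous results are recent.
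Duits and Van Peski~\cite{DVP25} found that Gamma weights keep their independence under domino shuffling.
They computed the free energy, and they determined the order of the fluctuations of the four turning points along the sides of the diamond by matching them with single directed polymers.
At any other point of the arctic curve a macroscopic number of lines is involved, and the averaged model has no known determinantal structure.

In this paper we determine the order of the fluctuations at these points for the model of~\cite{DVP25}.
It is $n^{1/2}$ for all values of the parameters, so arbitrarily weak disorder destroys the Airy behaviour.
To our knowledge, this exponent was not known for any dimer model with independent weights.

\subsubsection*{The disordered Aztec diamond}
Fix $\alpha,\beta>0$ and write $\Gam(z)$ for the Gamma law with shape $z$ and rate $1$.
Let $a_i(s)\sim\Gam(\alpha)$ and $b_i(s)\sim\Gam(\beta)$, for $i\ge1$ and $s\in\Z$, be independent.
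Consider the directed graph with the weighted edges
\[
(i-1,s)\xrightarrow{\ 1\ }(i,s),\qquad (i-1,s)\xrightarrow{a_i(s)}(i,s-1),\qquad (i,s)\xrightarrow{b_i(s)}(i,s-1).
\]
Let $Q$ be the law on families of $n$ vertex-disjoint paths, the $k$th going from $(0,k)$ to $(k,0)$, which is proportional to the product of the edge weights.
Its normalization is denoted by $Z_n$.

After a rotation by $45^\circ$ these are the usual lines of a domino tiling.
The three kinds of steps are the west, south and east dominoes, and north dominoes carry no line and have weight $1$.
Each of the $n^2$ cells of the Aztec diamond graph has two adjacent edges with weights $a_i(s),b_i(s)$ and two edges with weight $1$.
Thus $Q$ is the Gamma-disordered Aztec diamond of~\cite{DVP25}.
The uniform measure is the limit $\alpha=\beta\to\infty$.

The top path $X=X_n$ is the boundary of the north polar region, and $X_n(x)$ denotes the height at which it leaves column $x$.
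The symbols $\P$, $\E$ and $\Var$ refer to all the randomness, that of the weights and that of the paths.

\subsubsection*{The main results}
Let $\psi=\Gamma'/\Gamma$ and $\xi_0=\beta/(\alpha+\beta)$.
The centering is given by
\begin{equation}\label{defgamma}
\gamma(\xi)=\inf_{z>\beta}\cY(\xi,z),\qquad \cY(\xi,z)=\frac{\xi\,\psi'(z+\alpha)+(1-\xi)\,\psi'(z-\beta)}{\psi'(z)} .
\end{equation}
This function equals $1$ on $[0,\xi_0]$ and is smooth and strictly concave on $(\xi_0,1)$, see Lemma~\ref{lem:curve}.
Throughout, $K$ is a compact subinterval of $(\xi_0,1)$, and $C,c>0$ are constants that do not depend on $n$.

\begin{theorem}\label{thm:tails}
There are $C,c>0$ such that for all $n$, all integers $x\in nK$ and all $R>0$,
\[
\P\big(|X_n(x)-n\gamma(x/n)|\ge R\sqrt n\big)\le Ce^{-cR^2}.
\]
\end{theorem}

\begin{theorem}\label{thm:anti}
We have
\[
\lim_{\varepsilon\to0}\ \limsup_{n\to\infty}\ \sup_{x\in nK}\ \sup_{m\in\R}\ \P\big(m\le X_n(x)\le m+\varepsilon\sqrt n\big)=0 .
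\]
Together with Theorem~\ref{thm:tails}, this gives $cn\le\Var X_n(x)\le Cn$ for $x\in nK$ and large $n$.
\end{theorem}

For $\xi\in(\xi_0,1)$ let $L_n(x)=n\gamma(\xi)+\gamma'(\xi)(x-n\xi)$ be the tangent line.
Interpolate $X_n$ linearly and set
\[
X_n^{\rm resc}(t)=\frac{X_n(\xi n+tn^{3/4})-L_n(\xi n+tn^{3/4})}{n^{1/2}} .
\]

\begin{theorem}\label{thm:process}
The processes $X_n^{\rm resc}$ are tight for uniform convergence on compact sets.
For every limit point $\mathcal X$ and every $t$, the law of $\mathcal X(t)$ has no atoms and $\P(|\mathcal X(t)-\frac12\gamma''(\xi)t^2|\ge R)\le Ce^{-cR^2}$, with constants independent of $t$.
\end{theorem}

Cutting the diamond along $L_n+R\sqrt n$ amounts to conditioning $Q$ on the event that $X_n$ stays below this line.
For $\gamma'(\xi)=-1$ this is the horizontal cut of~\cite{FV19}.
Let
\[
q_n(R)=Q\big(X_n(x)\le L_n(x)+R\sqrt n\ \text{ for }0\le x<n\big)
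\]
be the ratio of the restricted and the unrestricted partition function.

\begin{theorem}\label{thm:cut}
For all $n$ and $R>0$ we have $\E[1-q_n(R)]\le Ce^{-cR^2}$ and $\E[q_n(-R)]\le Ce^{-cR^2}$.
\end{theorem}

\begin{remark}
The reflection that exchanges $\alpha$ and $\beta$ gives the same results for the west polar region.
We do not treat the other two polar regions, whose dominoes carry the random weights.
We also do not prove that the limit point in Theorem~\ref{thm:process} is unique.
\end{remark}

\subsubsection*{The method}
The exponents can be guessed as follows.
Away from the other lines, the top line is a directed polymer.
Over a length $\ell$ it wanders by $\ell^{2/3}$ instead of $\ell^{1/2}$, and this matches the curvature $\ell^2/n$ at $\ell=n^{3/4}$.
The same balance governs the local roughness of an area-constrained polymer~\cite{BGH18}.
It does not bound the distance from a deterministic curve, because the other $n-1$ lines might move collectively by much more.
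The main task is to exclude this.

In the spirit of the tangent method~\cite{CS16,Agg20}, we probe the boundary with a line that leaves it in a direction labelled by $z>\beta$.
Let $\Phi^z(w)$ compare the free energy of this line with that of a free polymer from a point $w$.
Path switching bounds the probability that the boundary reaches $w$ in terms of increments of $z\mapsto\Phi^z(w)$.
The mean of this function is explicit and has a cubic degeneracy on the curve.
At distance $n^{1/2}$ from the curve the relevant increments are therefore of size $n^{1/4}$, which is below the usual polymer scale $n^{1/3}$.

Our key estimate, Proposition~\ref{prop:conc}, shows that $\Phi^z(w)$ is concentrated to this precision.
We move the boundary condition into the interior of the diamond, where it becomes a defect column with independent weights.
An exact formula for exponential moments holds once the upper part of this column is modified.
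The effect of the modification is controlled by the position of the top line, hence by $\Phi$ on a larger scale.
This closes a recursion over scales.

Several tools come from earlier work.
The stationarity in Lemma~\ref{lem:burke} is the Burke property of~\cite{Sep12,CSS15}, and \eqref{shuffle} is the shuffle of~\cite{CD22,DVP25}.
The exponential identity is a many-line analogue of one for a single path, due to Rains~\cite{Rai00} and developed in~\cite{EJS21,EGO22,LS23}.
Playing exit points against fluctuations goes back to~\cite{BCS06}, and local comparison with stationary increments to~\cite{CP15}.

\subsubsection*{Outline}
Section~\ref{s:stat} introduces the stationary boundary conditions and the function $\Phi$.
The exact identity is proved in Section~\ref{s:defect} and the switching inequalities in Section~\ref{s:switch}.
Section~\ref{s:asymp} states the asymptotic estimates and derives Theorems~\ref{thm:tails} and~\ref{thm:anti} from them.
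Theorems~\ref{thm:process} and~\ref{thm:cut} follow in Section~\ref{s:ext}.
The asymptotic estimates are proved in Section~\ref{s:proofs}.

\section{Stationary boundary conditions}\label{s:stat}

We let paths leave column $x$ through additional vertices, one for each height $y$.
These form the \emph{slice} $x$ and are again written $(x,y)$.
The height at which a path $\pi$ crosses slice $x$ is $\pi(x)$.
Two paths \emph{meet} if they share a vertex.

For a positive sequence $c$ on $\Z$ define triangular matrices by
\[
(N_ch)(s-1)=c(s)h(s),\qquad B_c=1+N_c,\qquad M_c=1-N_c,\qquad G_c=M_c^{-1}.
\]
The transfer matrix from slice $i-1$ to slice $i$ is $C_i=G_{b_i}B_{a_i}$.
A \emph{layer} is a matrix $B_a$ with i.i.d.\ $\Gam(\alpha)$ weights or $G_b$ with i.i.d.\ $\Gam(\beta)$ weights.
A \emph{$z$-walk} is a positive function $g$ on $\Z$ whose ratios $g(s)/g(s-1)$ are i.i.d.\ $\Gam(z)$.
We use repeatedly that for independent $u\sim\Gam(p)$ and $v\sim\Gam(q)$, the variables $u+v\sim\Gam(p+q)$ and $u/(u+v)\sim\Beta(p,q)$ are independent.

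\begin{lemma}\label{lem:burke}
Let $z>\beta$, let $1/f$ be a $z$-walk with ratios $\omega(s)=f(s-1)/f(s)$, and let $\Lambda$ be an independent layer.
Put $f'=\Lambda f$ and $\omega'(s)=f'(s-1)/f'(s)$.
There is a layer $\Lambda'$ such that $(\omega',\Lambda')$ has the law of $(\omega,\Lambda)$ and
\begin{equation}\label{swap}
\Lambda G_\omega=G_{\omega'}\Lambda',\qquad (1/f')\Lambda'=1/f .
\end{equation}
The ratio $f(0)/f'(0)$ has law $\Beta(z,\alpha)$ if $\Lambda=B_a$, and $\Beta(z-\beta,\beta)$ if $\Lambda=G_b$.
It is independent of the weights of $\omega'$ and $\Lambda'$ at heights $\ge1$.
All these variables are functions of the weights of $\omega$ and $\Lambda$ at heights $\ge1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:burke}]
Put $U(s)=f(s-1)/f'(s-1)$.
If $\Lambda=B_a$, then $U=\omega/(\omega+a)$, and we have
\[
\omega'(s)=(\omega(s)+a(s))\,U(s+1),\qquad a'(s):=(\omega(s)+a(s))(1-U(s+1)).
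\]
Comparing coefficients gives $M_{\omega'}B_a=B_{a'}M_\omega$ and $(1/f')B_{a'}=1/f$.

If $\Lambda=G_b$, the series $f'$ converges because $\psi(\beta)<\psi(z)$.
With $I(s)=\omega(s)U(s+1)$ we have
\[
\omega'(s)=I(s)+b(s),\qquad U(s)=I(s)/\omega'(s),\qquad b'(s):=\omega(s)-I(s).
\]
Comparing coefficients gives $M_\omega M_b=M_{b'}M_{\omega'}$ and $(1/f)M_{b'}=1/f'$.
Iterating the last identity yields $1/f=(1/f')G_{b'}$, since the remainder is a product of factors $1-U(s)$ and tends to $0$.

In both cases the map that sends $U(s+1)$ and the two old weights at height $s$ to $U(s)$ and the two new weights preserves the product of the stated laws.
The variable $U(s+1)$ depends only on heights above $s$, and it has the stated Beta law.
In the second case this holds because $1/U(s)=1+b(s)/(\omega(s)U(s+1))$ is a contracting affine recursion, whose invariant law is unique.
Downward induction on $s$ finishes the proof.
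\end{proof}

For $\Lambda=B_a$ the map $(\omega,a)\mapsto(\omega',a')$ is a bijection, and it preserves the law for every $z>0$.
Its inverse at $z=\beta$ shows that for independent layers
\begin{equation}\label{shuffle}
G_bB_a=B_{\wt a}G_{\wt b},\qquad\text{where $(\wt a,\wt b)$ has the law of $(a,b)$.}
\end{equation}

Let $g^z$ and $1/f^z$, for $z>\beta$, be two families of $z$-walks, independent of each other and of the weights.
Within each family we couple the ratios so that they increase with $z$.
Define
\[
Z^z_+(x,\cdot)=g^zC_n\cdots C_{x+1},\qquad Z^z_-(x,\cdot)=C_x\cdots C_1f^z .
\]
By Lemma~\ref{lem:burke}, $Z^z_+(x,\cdot)$ and $1/Z^z_-(x,\cdot)$ are $z$-walks.
Objects with different signs on the same slice are independent.

For $w=(x,y)$, the \emph{forward $z$-path} $\sigma$ runs from $w$ to slice $n$, with probability proportional to its weight times $g^z(\sigma(n))$.
The \emph{backward $z$-path} runs from slice $0$ to $w$, with the factor $f^z(\sigma(0))$.
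Their laws are $P^z_{\pm,w}$, with normalizations $Z^z_\pm(w)$.
We also need two ensembles of disjoint paths.
\begin{itemize}
\item $Q^z_+$ has $n+1$ paths starting at $(0,1),\dots,(0,n+1)$. The lower $n$ end as under $Q$. The top path $\pi$ ends on slice $n$ and carries the factor $g^z(\pi(n))$.
\item $Q^z_-$ has $n$ paths ending as under $Q$. The lower $n-1$ start as under $Q$. The top path $\pi$ starts on slice $0$ at any height $\ge n$ and carries the factor $f^z(\pi(0))$.
\end{itemize}
In both cases $\pi'$ is the second path from the top, and $F^z_\pm$ is the partition function divided by $Z_n$.
Our main object is
\begin{equation}\label{defPhi}
\Phi^z_\pm(w)=\pm\log\frac{F^z_\pm}{Z^z_\pm(w)} .
\end{equation}
For an interval $I=[z_1,z_2]$ we write $(\inn,\out)=(z_1,z_2)$ in direction $+$ and $(\inn,\out)=(z_2,z_1)$ in direction $-$.
In both directions
\begin{equation}\label{defD}
D^I(w):=\Phi_\pm^{z_2}(w)-\Phi_\pm^{z_1}(w)=\log\frac{F^\out Z^\inn(w)}{F^\inn Z^\out(w)} .
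\end{equation}

\begin{lemma}\label{lem:mono}
Fix the weights and the boundary functions.
\begin{enumerate}
\item[(i)] The ratio $Z^\out(x,y)/Z^\inn(x,y)$ is nondecreasing in $y$.
\item[(ii)] The $z$-paths, and paths with two fixed ends, are stochastically increasing in the heights of their fixed ends.
\item[(iii)] The path $X$ under $Q$ lies stochastically between $\pi'$ and $\pi$ under $Q^z_\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
Statement (i) holds for the boundary functions by the coupling.
It is preserved by $C_i$, whose $2\times2$ minors are nonnegative.

For (ii) and (iii), record a path by its heights after each layer, using $-\infty$ once it has ended.
The pointwise maximum and minimum of two disjoint families are disjoint families with the same product of weights.
By Holley's inequality~\cite{Hol74}, a family is thus stochastically increasing in its endpoints and in any obstacle above or below it.
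This gives (ii).
It also gives (iii), after conditioning on the surplus top or bottom paths so that the two families have the same size.
\end{proof}

\section{Reformulation with a defect column}\label{s:defect}

Insert between slice $x$ and column $x+1$ a \emph{defect column}, which has only downward edges, with weights $\omega(s)$.
Its transfer matrix is $G_\omega$.
Let $f>0$ satisfy $f(s-1)=\omega(s)f(s)$.
We consider two ensembles of $n+1$ disjoint paths, which end at height $0$ in the $n+1$ columns.
\begin{itemize}
\item In the ensemble $\circ$ the paths start at $(0,1),\dots,(0,n+1)$. We let $\tau^\circ$ be the height at which the top path enters the defect column.
\item In the ensemble $\bullet$ the lower paths start at $(0,1),\dots,(0,n)$. The top path descends the defect column from $+\infty$, and its weight down to height $s$ is $f(s)$. We let $\tau^\bullet$ be the height at which it leaves this column.
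\end{itemize}
Denote the partition functions by $Z^\circ,Z^\bullet$ and the laws by $Q^\circ,Q^\bullet$.
Put
\[
\Phi(x,y)=\log\frac{Z^\circ f(y)}{Z^\bullet},
\]
which does not depend on the normalization of $f$, and
\[
H_{x,y}(z)=x\log\Gamma(z+\alpha)+(n-x)\log\Gamma(z-\beta)-(y-1)\log\Gamma(z).
\]

\begin{proposition}\label{prop:defect}
Let $0\le x<n$, and let the $\omega(s)$ be i.i.d.\ $\Gam(z)$ with $z>\beta$, independent of the other weights.
\begin{enumerate}
\item[(i)] $\Phi(x,y)$ has the law of $\Phi^z_+(x,y)$ and of $\Phi^z_-(x,y-1)$.
\item[(ii)] The random measure $Q^\circ(\tau^\circ\in\cdot)$ has the law of $Q^z_+(\pi(x)\in\cdot)$, and $Q^\bullet(\tau^\bullet-1\in\cdot)$ has the law of $Q^z_-(\pi(x)\in\cdot)$.
\item[(iii)] $\Phi(x,0)$ is distributed as a sum of $n+1$ independent logarithms of Gamma variables: one of shape $z$, $x$ of shape $z+\alpha$, and $n-x$ of shape $z-\beta$.
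\end{enumerate}
Moreover, let $y\ge0$ and $z-\lambda>\beta$. Let $\wt\Phi$ be $\Phi(x,y)$ computed with independent $\Gam(z-\lambda)$ defect weights at heights $s>y$ and $\Gam(z)$ weights at heights $s\le y$. Then
\begin{equation}\label{exact}
\E\,e^{\lambda\wt\Phi}=\exp\big(H_{x,y}(z)-H_{x,y}(z-\lambda)\big).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:defect}]
Start with the defect at $0$, with weights $\omega_0$ and function $f_0$.
Move it to the right by applying Lemma~\ref{lem:burke} twice per column, so that
\[
C_iG_{\omega_{i-1}}=G_{\omega_i}C_i',\qquad f_i=C_if_{i-1}.
\]
With the defect at $x$, the weights of $C'_1,\dots,C_x',\omega_x,C_{x+1},\dots,C_n$ are independent and have the required laws.
We compute $Z^\bullet$ at that position with the function $f_x$.

\emph{Step 1: one move.}
Consider the block formed by the defect column and the next column $C=G_bB_a$.
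Paths enter it at heights $\ge1$, and two of them end inside it.
Let $h$ be an input supported on heights $\ge1$, and let $t$ be the coefficient of the source at $+\infty$.
By \eqref{swap}, the output is the same before and after the move:
\[
o=C(G_\omega h+tf)=G_{\omega'}C'h+tf',\qquad f'=Cf .
\]
Before the move, the two endpoints inside the block receive $p(0)$ and $o(0)$, where $p=G_\omega h+tf$.
Since $h(0)=0$, we have $p(0)=\omega(1)p(1)$, and so
\[
\Big(1+\frac{a(1)}{\omega(1)}\Big)p(0)=(B_ap)(0)=o(0)-b(1)o(1).
\]
After the move, the two endpoints receive $(M_{\omega'}o)(0)=o(0)-\omega'(1)o(1)$ and $o(0)$.
In both cases the pair is an invertible linear image of $(o(0),o(1))$.

By the Lindstr\"om--Gessel--Viennot formula, the weight of the block with prescribed entrances and exits is a determinant.
The move therefore multiplies it by a constant, which depends neither on the entrances and exits nor on the presence of the source at $+\infty$.
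Hence $Z^\circ/Z^\bullet$ is unchanged, and so are the laws of the paths outside the block.

\emph{Step 2: the extreme positions.}
With the defect at $n$, the ensemble $\circ$ is $Q^z_+$ for the columns $C_i'$ and $g^z=1/f_n$.
There $Z^\circ/Z^\bullet=F^z_+$, and $Z_+^z(x,\cdot)=1/f_x$ by \eqref{swap}.

With the defect at $0$, the lowest path takes the edge $\omega_0(1)$ and ends, and the other paths from slice $0$ cannot move in the defect column.
The remaining $n$ paths pass through $(1,1),\dots,(n,1)$ before their last steps.
Thus $\circ$ and $\bullet$ are $Q$ and $Q^z_-$ shifted up by one, with $f^z=f_0$.
There $Z^\bullet/Z^\circ=F^z_-$ and $Z^z_-(x,\cdot)=f_x$.
Together with Step 1, this proves (i) and (ii).

\emph{Step 3: the law of $\Phi(n,0)$.}
We drop the primes, so that $e^{\Phi(n,0)}=F_+/g(0)$.
By \eqref{shuffle} and induction,
\[
C_i\cdots C_1=\mathcal B_i\,\wt G_i\cdots\wt G_1,
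\]
where $\mathcal B_i$ is a product of $i$ independent layers of type $B$.
Let $\wt M_j=\wt G_j^{-1}$ and $\mathcal M=\wt M_1\cdots\wt M_n$.
The partition function of $Q_+$ is the determinant, on the heights $1,\dots,n+1$, of the row vectors
\[
\varphi_i=\delta_0C_i\cdots C_1\quad(1\le i\le n),\qquad \varphi=(g\mathbf 1_{\ge1})C_n\cdots C_1 .
\]
For any row vector $v$, the number $(v\mathcal M)(n+1)$ equals $v(n+1)$ plus a fixed linear combination of $v(1),\dots,v(n)$.
The vector $\varphi_i\mathcal M=\delta_0\mathcal B_i\wt M_{i+1}\cdots\wt M_n$ is supported in $[0,n]$.
A column operation therefore gives $F_+=(\varphi\mathcal M)(n+1)=(g\mathcal B_n)(n+1)$.

Suppose that the ratios $\omega(s)=u(s)/u(s-1)$ are i.i.d.\ $\Gam(z)$ for $s>j$, and let $u'=uB_a$.
Then $u'(j+1)/u(j)=(\omega+a)(j+1)$ has law $\Gam(z+\alpha)$.
The ratios of $u'$ at heights $s>j+1$ are $(\omega+a)(s)\cdot\frac{\omega}{\omega+a}(s-1)$, so they are i.i.d.\ $\Gam(z)$ and independent of it.
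Starting from $j=1$, we see that $F_+/g(0)$ is a product of one $\Gam(z)$ variable and $n$ $\Gam(z+\alpha)$ variables, all independent.

\emph{Step 4: conclusion.}
By Step 1, $e^{\Phi(x,0)}=e^{\Phi(n,0)}f_x(0)/f_n(0)$.
By Lemma~\ref{lem:burke}, the last ratio is a product of $n-x$ variables $\Beta(z,\alpha)$ and $n-x$ variables $\Beta(z-\beta,\beta)$.
These are independent of each other and of $\Phi(n,0)$, which involves only heights $\ge1$.
Multiplying the moments gives, for $z+\lambda>\beta$,
\begin{equation}\label{base}
\E\,e^{\lambda\Phi(x,0)}=\exp\big(H_{x,0}(z+\lambda)-H_{x,0}(z)\big),
\end{equation}
which is (iii).
Finally,
\begin{equation}\label{row}
\Phi(x,y)=\Phi(x,0)-\sum_{s=1}^y\log\omega(s).
\end{equation}
The factor $\omega^{-\lambda}$ turns the $\Gam(z)$ density into $\Gamma(z-\lambda)/\Gamma(z)$ times the $\Gam(z-\lambda)$ density.
Hence \eqref{exact} follows from \eqref{base} with $z-\lambda$ in place of $z$.
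\end{proof}

\section{Path switching approach}\label{s:switch}

In this section the weights and the boundary functions are fixed.
For a free path $\sigma$ we write $\sigma\succ\pi$ if $\sigma$ lies above $\pi$ and does not meet it, on the part of the graph that $\sigma$ traverses.
The \emph{escape probability} is
\[
\cE^z_\pm(w)=(Q\otimes P^z_{\pm,w})(\sigma\succ X).
\]
By Lemma~\ref{lem:mono} it is nondecreasing in the height of $w$.
A slice $x'$ is \emph{ahead} of $x$ if $\pm(x'-x)>0$.
We omit the sign when a statement holds in both directions.

\begin{lemma}\label{lem:tails}
Let $w=(x,y)$ and $w'=(x',y')$ with $x'$ ahead of $x$, and let $D=D^I$. Then
\begin{gather}
Q^\inn(\pi(x)\ge y)\le2e^{D(w)},\qquad 1-\cE^\out(w)\le 2e^{D(w)},\label{sw1}\\
\cE^\inn(w)\le Q^\out(\pi(x)>y)+2e^{-D(w)},\label{sw2}\\
P^\inn_w(\sigma(x')\ge y')\le e^{D(w')-D(w)},\qquad P^\out_w(\sigma(x')\le y')\le e^{D(w)-D(w')}.\label{sw3}
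\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tails}]
We treat direction $+$.
In direction $-$ one exchanges initial parts of paths instead of final parts.
Write $s=\pi(n)$ and $s'=\sigma(n)$.

Consider a configuration of $Q^\inn\otimes P^\out_w$ in which $\sigma\succ\pi$ fails.
We map it to a configuration of $Q^\out\otimes P^\inn_w$ of at least the same weight.
If $s'\le s$, keep the paths and use $g^\inn(s)g^\out(s')\le g^\out(s)g^\inn(s')$.
If $s'>s$, the two paths meet, and we exchange their parts after the last common vertex.
The new top path lies above the old one, so it avoids the lower paths.
Each of the two maps is injective.
By \eqref{defD}, the probability that $\sigma\succ\pi$ fails is thus at most $2e^{D(w)}$.
This gives \eqref{sw1}, using Lemma~\ref{lem:mono}(iii) for the second bound.

Next consider a configuration of $Q^\out\otimes P^\inn_w$ with $\pi(x)\le y$ and $\sigma\succ\pi'$.
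If $s\le s'$, keep the paths.
If $s>s'$, then $\pi$ and $\sigma$ meet, and we exchange their parts after the last common vertex.
The new top path avoids $\pi'$ because $\sigma$ does.
The image is a configuration of $Q^\inn\otimes P^\out_w$ of at least the same weight, so the event has probability at most $2e^{-D(w)}$.
Since $\pi'$ is stochastically below $X$, we get \eqref{sw2}.

For \eqref{sw3} let $\rho=Z^\out/Z^\inn$, a constant multiple of $e^{-D}$.
The mean of $\rho(x',\sigma(x'))$ under $P_w^\inn$ is $\rho(w)$, and the mean of its inverse under $P_w^\out$ is $1/\rho(w)$.
Apply Markov's inequality and Lemma~\ref{lem:mono}(i).
\end{proof}

\begin{lemma}\label{lem:exc}
Let $W(s)=Z_-^{z_-}(x,s)\,Z_+^{z_+}(x,s)$, where $z_\pm>\beta$. For any set $J$ of heights below $y$,
\begin{equation}\label{exc1}
Q(X(x)\in J)\le\cE_-^{z_-}(x,y)+\cE_+^{z_+}(x,y)+\sum_{s\in J}\frac{W(s)}{W(y)} .
\end{equation}
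For $w=(x,y)$, for $x'$ ahead of $x$ and any heights $y',y^*$,
\begin{equation}\label{exc2}
Q\big(X(x)\ge y,\ X(x')\le y'\big)\le2P^z_w(\sigma(x')\le y')+P^z_w(\sigma(x')>y^*)+\cE^z(x',y^*).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:exc}]
Suppose that a free path $\sigma$ lies above $X$ on some slice and meets $X$ on both sides of it.
Exchange the parts of $\sigma$ and $X$ between the two common vertices nearest to that slice.
The new top path avoids the lower paths, the total weight is preserved, and the map is injective.

For \eqref{exc1}, let $\sigma$ consist of the backward and the forward path from $(x,y)$, and let $X(x)=s<y$.
If neither half escapes, the exchange applies and produces a free path through $(x,s)$.
This event therefore has probability at most $W(s)/W(y)$.

For \eqref{exc2}, suppose that the event on the left occurs and that $y'<\sigma(x')\le y^*$.
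Then $\sigma$ meets $X$ between the slices $x$ and $x'$.
The probability that it does not meet $X$ again beyond $x'$ is at most $\cE^z(x',y^*)$.
If it does, the exchange produces a free path from $w$ with height at most $y'$ on slice $x'$.
\end{proof}

\section{Asymptotic statements}\label{s:asymp}

The lemma and the three propositions of this section are proved in Section~\ref{s:proofs}.

\begin{lemma}\label{lem:curve}
The function $\gamma$ is continuous and concave on $[0,1]$ and equals $1$ on $[0,\xi_0]$.
For $\xi\in(\xi_0,1)$ the infimum in \eqref{defgamma} is attained at a unique point $z(\xi)$, and $\partial_z^2\cY>0$ there.
The function $z(\xi)$ is smooth with $z'<0$.
With $m(z)=\partial_\xi\cY(\xi,z)$, we have $\gamma'(\xi)=m(z(\xi))<0$ and $\gamma''<0$.
\end{lemma}

Put $z_x=z(x/n)$, $y_x=n\gamma(x/n)$ and $Y_x(z)=n\cY(x/n,z)$.
Then $x\mapsto Y_x(z)$ is a straight line of slope $m(z)$, and
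\begin{equation}\label{quad}
Y_x(z)-y_x=\kappa_x\,n(z-z_x)^2+O(n|z-z_x|^3).
\end{equation}
Here $\kappa_x$ is a smooth positive function of $x/n$.
Define
\begin{equation}\label{defS}
S_{x,y}(z)=x\psi(z+\alpha)+(n-x)\psi(z-\beta)-y\psi(z),\qquad S_{x,y}'(z)=\psi'(z)\big(Y_x(z)-y\big).
\end{equation}

From now on $x\in nK$, and $K$ is enlarged slightly when needed.
The parameter $\delta$ satisfies $0<\delta\le\delta_0$ for a small constant $\delta_0$.
An event is \emph{negligible} if its probability is at most $Ce^{-cn\delta^4}$.
A random variable $V\ge0$ is negligible if $\E\min(V,1)$ obeys the same bound.
In proving such bounds we may assume that $n\delta^4\ge1$ and that $n$ is large.
Then $n\delta^2\ge n^{1/2}$ and $n\delta^3\ge n^{1/4}$, so integer parts play no role and are omitted.

\begin{proposition}\label{prop:conc}
Let $A,\varepsilon>0$.
Uniformly in $|z-z_x|\le A\delta$ and $|y-y_x|\le An\delta^2$, the event
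\[
|\Phi^z_\pm(x,y)-S_{x,y}(z)|>\varepsilon n\delta^3
\]
is negligible. The constants $C,c,\delta_0$ depend on $A$ and $\varepsilon$.
\end{proposition}

In this range $D^I(x,y)$ is thus within $2\varepsilon n\delta^3$ of $\int_IS'_{x,y}$, outside a negligible event.
In particular, for any fixed $c'>0$,
\begin{equation}\label{gap}
\int_IS'_{x,y}\le-c'n\delta^3\quad\Longrightarrow\quad e^{D^I(x,y)}\text{ is negligible}.
\end{equation}
Likewise $e^{-D^I(x,y)}$ is negligible if the integral is at least $c'n\delta^3$.

\begin{proposition}\label{prop:free}
Let $z\in z(K)$, and let $\sigma$ be the forward or backward $z$-path from any point $(x,y)$.
For $r>0$ and $\ell\ge1$ with $0\le x\pm\ell\le n$,
\[
\P\big(|\sigma(x\pm\ell)-y\mp\ell m(z)|\ge r\big)\le C\exp\big(-c\min(r^3/\ell^2,\ell)\big).
\]
\end{proposition}

\begin{proposition}\label{prop:escape}
The escape probability $\cE^z_\pm(x,y)$ is negligible in each of the cases
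\begin{enumerate}
\item[(a)] $z=z_x\mp2\delta$ and $y\le Y_x(z_x\mp\delta)$,
\item[(b)] $z=z_x\pm\delta$ and $y\le y_x-35\kappa_xn\delta^2$.
\end{enumerate}
\end{proposition}

We also use an elementary bound.
Let $\omega(s)$ be i.i.d.\ $\Gam(z)$ with $z$ in a compact set, and fix $\varepsilon>0$.
The exponential maximal inequality, with a tilt of order $\delta$, shows that outside a negligible event
\begin{equation}\label{rw}
\Big|\sum_{s=1}^t\big(\log\omega(s)-\psi(z)\big)\Big|\le\varepsilon\delta t+\varepsilon n\delta^3\qquad\text{for all }t\ge0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
Let $y=y_x+n\delta^2$ and $I=[z_x,z_x+\eta\delta]$.
For a small constant $\eta$, we have $Y_x-y\le-n\delta^2/2$ on $I$ by \eqref{quad}.
By \eqref{sw1} and \eqref{gap}, $Q(X(x)\ge y)\le1-\cE^\out_+(x,y)$ is negligible.

For the other tail, apply \eqref{exc1} with
\[
z_\pm=z_x\pm\delta,\qquad y=y_x-35\kappa_xn\delta^2,\qquad J=(-\infty,y-n\delta^2].
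\]
The two escape probabilities are negligible by Proposition~\ref{prop:escape}(b).
The function $\log W$ is a random walk whose steps have mean $\psi(z_x+\delta)-\psi(z_x-\delta)\ge c\delta$.
By \eqref{rw}, outside a negligible event $W(y-t)/W(y)\le e^{-c\delta t/2}$ for all $t\ge n\delta^2$.
The sum in \eqref{exc1} is then at most $C\delta^{-1}e^{-cn\delta^3/2}$, which is negligible.

We have shown that $\P(|X(x)-y_x|\ge Cn\delta^2)\le Ce^{-cn\delta^4}$ for $\delta\le\delta_0$.
This is the theorem for $R\le c\sqrt n$.
Larger $R$ are covered by decreasing $c$, since $|X(x)-y_x|\le n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anti}]
By Theorem~\ref{thm:tails} it suffices to consider $|m-y_x|\le M\sqrt n$ with $M$ fixed.
Passing to a subsequence, we may assume that $x/n\to\xi$.
Let $\delta=Tn^{-1/4}$ and $z_\pm=z_x\mp2\delta$.
By \eqref{quad}, $Y_x(z_x\mp\delta)\ge m+\sqrt n$ when the constant $T$ is large.

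Apply \eqref{exc1} with $J=[m,m+\varepsilon\sqrt n]$ and with $y$ a maximizer of $W$ on $J'=(m+\varepsilon\sqrt n,m+\sqrt n]$.
This choice is allowed, because \eqref{exc1} holds for fixed weights and boundary functions.
By monotonicity in $y$ and Proposition~\ref{prop:escape}(a), the escape probabilities have expectation at most $Ce^{-cT^4}$.
The sum is at most
\[
(\varepsilon\sqrt n+1)\exp\Big(\max_J\log W-\max_{J'}\log W\Big).
\]
The steps of $\log W$ are i.i.d., each the difference of the logarithms of independent $\Gam(z_+)$ and $\Gam(z_-)$ variables.
By Donsker's theorem, $n^{-1/4}\log\big(W(m+t\sqrt n)/W(m)\big)$ converges to a Brownian motion $\mathsf B$ with variance $2\psi'(z(\xi))$ and drift $-4T\psi'(z(\xi))$.
Hence
\[
\limsup_{n\to\infty}\P(X(x)\in J)\le Ce^{-cT^4}+\P\Big(\max_{[0,\varepsilon]}\mathsf B\ge\max_{[\varepsilon,1]}\mathsf B\Big).
\]
The last term tends to $0$ with $\varepsilon$, uniformly in $\xi\in K$.
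Let $\varepsilon\to0$ and then $T\to\infty$.
\end{proof}

\section{Extension to the process and to restricted domains}\label{s:ext}

Write $\Delta(x)=X_n(x)-y_x$.

\begin{proposition}\label{prop:incr}
There is $c_0>0$ such that for $1\le\ell\le n^{3/4}$ and $1\le u\le c_0\ell^{1/3}$,
\[
\P\big(|\Delta(x+\ell)-\Delta(x)|\ge u\ell^{2/3}\big)\le Cn\ell^{-4/3}e^{-cu^3}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:incr}]
Put $x'=x+\ell$, $r=u\ell^{2/3}$, $\delta=\eta r/\ell$ and $h=\kappa_{x'}n\delta^2$, where $\eta$ is a small constant.
We may assume that $u$ is large.
Since $n\ge\ell^{4/3}$, we then have
\[
n\delta^4\ge\eta^4u^3,\qquad 1\le h/r\le Cun\ell^{-4/3}.
\]
Let $z=z_{x'}-2\delta$.
For small $\eta$ and large $u$,
\[
|\ell m(z)-(y_{x'}-y_x)|\le C(\ell\delta+\ell^2/n)\le r/4 .
\]

By Theorem~\ref{thm:tails}, the event $|\Delta(x)|>h/8$ is negligible.
Suppose that it does not occur and that $\Delta(x')-\Delta(x)\le-r$.
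Then for one of $O(h/r)$ deterministic heights $y\le y_x+h/8$ we have
\[
X(x)\ge y,\qquad X(x')\le y':=y+y_{x'}-y_x-3r/4 .
\]
Apply \eqref{exc2} in direction $+$ with $y^*=y_{x'}+h/2$.
The first two terms require a deviation of at least $r/8$ in Proposition~\ref{prop:free}.
The third is negligible by Proposition~\ref{prop:escape}(a).
So all three have expectation at most $Ce^{-cu^3}$, and we sum over $y$.

The event $\Delta(x)-\Delta(x')\le-r$ is treated in the same way, with the backward path from slice $x'$ and $z=z_x+2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:process}]
Consider a window in $nK$ whose length $\ell_0$ is the largest power of $2$ not exceeding $n^{3/4}$.
Let $1\le u\le n^{1/20}$.
Apply Proposition~\ref{prop:incr} to the dyadic subintervals of length $\ell_j=2^{-j}\ell_0\ge n^{2/5}$, with $u2^{j/6}$ in place of $u$.
The failure probabilities sum to at most
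\[
\sum_jC2^{7j/3}\exp(-cu^32^{j/2})\le Ce^{-cu^3}.
\]
Outside this event, every increment at level $j$ is at most $u2^{-j/2}\sqrt n$.
Between the points of the finest grid we use that $X_n$ is nonincreasing and that $y_x$ is Lipschitz.
Thus, with probability at least $1-Ce^{-cu^3}$, for all $x,x'$ in the window
\begin{equation}\label{holder}
|\Delta(x)-\Delta(x')|\le Cu\sqrt n\,\big(|x-x'|/n^{3/4}\big)^{1/2}+Cun^{2/5}.
\end{equation}
For $x=\xi n+tn^{3/4}$ we have $y_x-L_n(x)=\frac12\gamma''(\xi)t^2\sqrt n+O(n^{1/4})$, locally uniformly in $t$.
Tightness follows from \eqref{holder} and Theorem~\ref{thm:tails}.
The properties of the limit follow from Theorems~\ref{thm:tails} and~\ref{thm:anti}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
The second bound is Theorem~\ref{thm:tails} at $x=\xi n$.
For the first we may assume $1\le R\le C\sqrt n$.
In each of the windows above,
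\[
\P\big(\max\Delta\ge u\sqrt n\big)\le Ce^{-cu^2}\qquad\text{for }u\ge1 .
\]
This follows from \eqref{holder} and Theorem~\ref{thm:tails} if $u\le n^{1/20}$, and from a union bound otherwise.
By Lemma~\ref{lem:curve}, $L_n(x)-y_x\ge c(x-\xi n)^2/n$ for $0\le x\le n$.
Summing over windows, the probability that $X_n$ exceeds $L_n+R\sqrt n$ somewhere in $nK$ is at most
\[
\sum_{j\ge0}Ce^{-c(R+j^2)^2}\le Ce^{-cR^2}.
\]
Choose $K=[\xi_1,\xi_2]$ so large that $L_n(\xi_1n)\ge n$ and $L_n(n)\ge n\gamma(\xi_2)+cn$.
For $x\le\xi_1n$ we have $X_n(x)\le n\le L_n(x)$.
For $x\ge\xi_2n$ we have $X_n(x)\le X_n(\xi_2n)\le L_n(n)\le L_n(x)$, except with probability $Ce^{-cn}\le Ce^{-c'R^2}$.
\end{proof}

\section{Proofs of asymptotics}\label{s:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:curve}]
Let $E_z$ be the expectation for the probability density on $t>0$ proportional to $te^{-zt}/(1-e^{-t})$.
The integral formula for $\psi'$ gives
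\[
\cY(\xi,z)=E_z[\phi(t)],\qquad\phi(t)=\xi e^{-\alpha t}+(1-\xi)e^{\beta t}.
\]
The function $\phi$ is strictly convex, with $\phi(0)=1$ and $\phi'(0)=(\alpha+\beta)(\xi_0-\xi)$.
As $z\to\infty$ we have $\cY=1+\phi'(0)/z+O(z^{-2})$.
Hence $\gamma=1$ on $[0,\xi_0]$.
As an infimum of affine functions, $\gamma$ is concave and upper semicontinuous on $[0,1]$, so it is continuous.

For $\xi\in(\xi_0,1)$ we have $\gamma(\xi)<1$, and $\cY\to\infty$ as $z\downarrow\beta$.
So the infimum is attained.
The function $\psi'(z)(\cY(\xi,z)-\gamma(\xi))$ is the Laplace transform of a function with at most two sign changes.
By Descartes' rule for Laplace transforms~\cite[Part V]{PS76}, it has at most two real zeros, counted with multiplicity.
The minimizer is therefore unique and nondegenerate.

Finally, $m(z)=E_z[e^{-\alpha t}-e^{\beta t}]<0$, and $m'(z)>0$ because the integrand decreases in $t$.
The implicit function theorem gives $z'=-m'/\partial_z^2\cY<0$, $\gamma'=m(z(\xi))$ and $\gamma''=m'z'<0$.
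\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
By Proposition~\ref{prop:defect}(i) it suffices to treat $\Phi(x,y)$ with a $\Gam(z)$ defect, since a shift of $y$ by one changes $S$ by $O(1)$.
After rescaling $\delta$, it is enough to consider the range
\begin{equation}\label{box}
|z-z_x|\le\delta,\qquad|y-y_x|\le An\delta^2,
\end{equation}
with $A$ large and $\varepsilon$ small.
Let $p(\delta)$ be the supremum over \eqref{box} of $\P(|\Phi(x,y)-S_{x,y}(z)|>\varepsilon n\delta^3)$.
We claim that
\begin{equation}\label{rec}
p(\delta)\le Ce^{-cn\delta^4}+4p(2\delta)\qquad\text{for }n^{-1/4}\le\delta\le\delta_0/2 .
\end{equation}
For $\delta_0/2<\delta\le\delta_0$ we have $p(\delta)\le Ce^{-cn}$, by \eqref{row}, Proposition~\ref{prop:defect}(iii) and Chernoff's bound.
Iterating \eqref{rec} then gives
\[
p(\delta)\le\sum_{j\ge0}C4^je^{-c16^jn\delta^4}\le C'e^{-cn\delta^4},
\]
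which is the proposition.
It remains to prove \eqref{rec}.
Fix $z$ and $y$ as in \eqref{box}.

\emph{Step 1: the top path stays low.}
Let $y_1=y_x+3An\delta^2$.
Take $I=[z,z+\delta]$ in direction $+$ and $I=[z-\delta,z]$ in direction $-$, so that $z$ is the inner parameter in both cases.
For large $A$, \eqref{quad} gives $Y_x-y_1\le-n\delta^2$ on $I$.
Hence $\int_IS'_{x,y_1}\le-c_1n\delta^3$, where $c_1>0$ does not depend on $\varepsilon$.

The endpoints of $I$, together with the height $y_1$ or $y_1+1$, satisfy \eqref{box} with $2\delta$ in place of $\delta$.
If $16\varepsilon\le c_1/4$, it follows that
\[
D^I(x,y_1)\le-c_1n\delta^3/2
\]
except with probability $2p(2\delta)$.
For $t\ge y_1$, the difference $D^I(x,y_1)-D^I(x,t)$ is a sum of $t-y_1$ logarithms of i.i.d.\ Gamma variables minus another such sum, whose shape is smaller by $\delta$.
Applying \eqref{rw} to each sum, we see that outside a negligible event the difference is at least $c_2\delta(t-y_1)-c_1n\delta^3/2$ for all $t\ge y_1$.
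Then \eqref{sw1} gives $Q^z_\pm(\pi(x)\ge t)\le2e^{-c_2\delta(t-y_1)}$.

Let $y_2=y_x+4An\delta^2$.
By Proposition~\ref{prop:defect}(ii), except with probability $4p(2\delta)+Ce^{-cn\delta^4}$,
\begin{equation}\label{tautail}
Q^\circ(\tau^\circ\ge t),\ Q^\bullet(\tau^\bullet\ge t)\le2e^{-c_2\delta(t-y_2)}\qquad\text{for all }t\ge y_2 .
\end{equation}

\emph{Step 2: modifying the defect above $y$.}
Let $\lambda=\pm\eta\delta$, with a small constant $\eta$ chosen below.
For $s>y$ replace $\omega(s)$ by $\wt\omega(s)\sim\Gam(z-\lambda)$.
We couple the two, independently in $s$, so that the smaller divided by the larger has law $\Beta(\min(z,z-\lambda),|\lambda|)$.
Put
\[
V(t)=\sum_{y<s\le t}\big|\log(\wt\omega(s)/\omega(s))\big| .
\]
The exponential moment of order $\beta/2$ of each summand is at most $e^{C|\lambda|}$.
By the maximal inequality, outside a negligible event
\begin{equation}\label{Vbound}
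V(t)\le C_2|\lambda|(t-y)^++\varepsilon n\delta^3/16\qquad\text{for all }t .
\end{equation}

Normalize $f(0)=1$.
In the ensemble $\circ$, the defect column contributes the product of $\omega(s)$ over its occupied edges, and these all have $s\le\tau^\circ$.
In the ensemble $\bullet$, it contributes the product of $1/\omega(s)$ over its vacant edges with $s\ge1$, and these all have $s\le\tau^\bullet$.
The value $f(y)$ is not affected by the modification.
Using Jensen's inequality for the lower bounds, we obtain
\begin{equation}\label{response}
|\wt\Phi-\Phi(x,y)|\le\log E^\circ\big[e^{V(\tau^\circ)}\big]+\log E^\bullet\big[e^{V(\tau^\bullet)}\big],
\end{equation}
where $E^\circ,E^\bullet$ are the expectations for $Q^\circ,Q^\bullet$ with the unmodified weights.

Suppose that \eqref{tautail} and \eqref{Vbound} hold and that $C_2\eta\le c_2/2$.
Since $y_2-y\le5An\delta^2$, each term on the right of \eqref{response} is at most
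\[
\log3+5AC_2\eta\,n\delta^3+\varepsilon n\delta^3/16 .
\]
For small $\eta$ and large $n$ this gives $|\wt\Phi-\Phi(x,y)|\le\varepsilon n\delta^3/2$.

\emph{Step 3: the exact identity.}
We have $H'_{x,y}=S_{x,y}+\psi$.
By \eqref{quad} and \eqref{defS}, $|H_{x,y}''|\le Cn\delta^2$ between $z$ and $z-\lambda$.
Hence \eqref{exact} gives
\[
\E\exp\big(\lambda(\wt\Phi-H'_{x,y}(z))\big)\le\exp(C\eta^2n\delta^4).
\]
By Markov's inequality, for $\lambda=\pm\eta\delta$,
\[
\P\big(\pm(\wt\Phi-H'_{x,y}(z))>\varepsilon n\delta^3/4\big)\le\exp\big(-(\varepsilon\eta/4-C\eta^2)n\delta^4\big).
\]
This is negligible for small $\eta$.
Combining both signs of $\lambda$ with Step 2 proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
We may assume $\ell^{2/3}\le r\le c_0\ell$ with $c_0$ small.
The first $\ell$ steps of $\sigma$ are governed by $\ell$ columns and an independent $z$-walk on slice $x\pm\ell$.
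The law of the displacement thus depends only on $z$, $\ell$ and the direction, and we are free to choose $n$ and $w$.

Take $n=\lceil\ell^2/r\rceil$ and $\delta=\ell/n$.
Then $r/2\le n\delta^2\le r$, and $n\delta^4$ is of order $r^3/\ell^2$.
Choose $x$ with $|z_x-z|\le C/n$, and put
\[
w=(x,y_x),\qquad w'=(x\pm\ell,\ y_x\pm\ell m(z)+r).
\]
Both points are in the range of Proposition~\ref{prop:conc}.
Let $I$ have length $\eta\delta$ and inner endpoint $z$.
For $u\in I$ and small $\eta$,
\[
S'_{w'}(u)-S'_w(u)=\psi'(u)\big(\pm\ell(m(u)-m(z))-r\big)\le-cr .
\]
By Proposition~\ref{prop:conc}, $e^{D^I(w')-D^I(w)}$ is negligible, and the first bound in \eqref{sw3} gives the upper tail.
For the lower tail, replace $r$ by $-r$, let $z$ be the outer endpoint of $I$, and use the second bound in \eqref{sw3}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
Put $z_j=z_x\mp j\delta$ and $h=\kappa_xn\delta^2$.
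By monotonicity it suffices to take the largest allowed $y$ in each case.

(a) Let $w=(x,Y_x(z_1))$.
Let $I_1$ be the interval between $z_0$ and $z_1$, and $I_2$ the one between $z_1$ and $z_2$.
Then $z_1$ is the inner endpoint of $I_1$ and the outer endpoint of $I_2$.
By \eqref{sw2} and \eqref{sw1},
\[
\cE^{z_2}(w)\le2e^{D^{I_1}(w)}+2e^{-D^{I_2}(w)} .
\]
By \eqref{quad}, the integrals of $S'_w$ over $I_1$ and $I_2$ are $-\frac23\psi'(z_x)h\delta$ and $\frac43\psi'(z_x)h\delta$, up to factors $1+o(1)$ as $\delta\to0$ and $n\to\infty$.
Both terms are therefore negligible by \eqref{gap}.

(b) Choose $x'$ ahead of $x$ with $z_{x'}=z_x\mp5\delta+O(1/n)$, so that $|x'-x|$ is of order $n\delta$.
We measure \emph{levels} on each slice from the curve, and we drop errors that are small multiples of $h$.
Keep the point $w$ of part (a), which has level $h$.
Let $w'=(x',y')$ have level $5h$.
We need three estimates.
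\begin{enumerate}
\item The line $Y_\cdot(z_2)$ has level $4h$ at $x$ and $9h$ at $x'$. The parallel line through $w$ thus has level $6h$ at $x'$. By Proposition~\ref{prop:free}, $P^{z_2}_w(\sigma(x')<y')$ is negligible.
\item Let $I$ be the interval between $z_{x'}$ and $z_2$, whose outer endpoint is $z_2$. The integral of $S'_{w'}$ over $I$ is $(9-15)\psi'(z_x)h\delta$ to leading order. By \eqref{sw1} and \eqref{gap}, $1-\cE^{z_2}(w')$ is negligible.
\item Let $z=z_x\pm\delta$ and $v=(x,y_x-35h)$. The line $Y_\cdot(z)$ has level $h$ at $x$ and $36h$ at $x'$. The parallel line through $v$ thus has level $0$ at $x'$. By Proposition~\ref{prop:free}, $P^z_v(\sigma(x')>y')$ is negligible.
\end{enumerate}

Given $X$, let $q(X)$ be the probability that the free path with fixed ends $w$ and $w'$ satisfies $\sigma\succ X$.
Condition on $\sigma(x')$ and use Lemma~\ref{lem:mono}(ii) to get
\begin{align*}
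P^{z_2}_w(\sigma\succ X)&\ge P^{z_2}_w(\sigma(x')\ge y')\;q(X)\;P^{z_2}_{w'}(\sigma\succ X),\\
P^z_v(\sigma\succ X)&\le P^z_v(\sigma(x')>y')+q(X).
\end{align*}
For numbers in $[0,1]$ we have $q\le pqp'+(1-p)+(1-p')$.
Averaging over $X$, we conclude that
\[
\cE^z(v)\le P^z_v(\sigma(x')>y')+\cE^{z_2}(w)+P^{z_2}_w(\sigma(x')<y')+\big(1-\cE^{z_2}(w')\big).
\]
All four terms are negligible, by part (a) and the three estimates.
\end{proof}

\end{document}
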